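# Universal rate and normal form of neck pinches in the classical Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-phase Stefan problem describes ice melting in water. At a neck pinch the ice collapses onto a subspace of positive dimension and of codimension $k\ge2$, as when a bridge of ice breaks in $\mathbb R^3$. We determine the asymptotics of every such singularity, with no symmetry or genericity assumption. The cross-sections become ellipsoids and shrink at an explicit rate that depends only on $k$. The profile along the neck carries an iterated logarithm and is determined by an orthogonal projection, and every projection occurs. The proof weights tangential derivatives by the reciprocal of the temperature and combines this with a Hopf-type inequality, in loose analogy with an idea of Hadžić, Navarro & Shkoller.

**Contents.** 1. Introduction to the problem. 2. Main results. 3. The Hopf-type inequality and the outer expansion. 4. Weighted estimates. 5. Dynamics of the neck: proofs of Theorems 2.1 and 2.2. 6. Existence of necks: proof of Theorem 2.3. Appendix A. Basic inequalities.

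## 1. Introduction to the problem

### 1.1. Problem formulation

We consider the temperature $u\ge0$ of water surrounding ice that is kept at zero degrees:
$$u_t-\Delta u=0\ \text{ in }\{u>0\},\qquad u_t=|\nabla u|^2\ \text{ on }\partial\{u>0\}.$$
Integration in time [D] turns this system, locally, into
$$w_t-\Delta w=-\chi_{\{w>0\}},\qquad w\ge0,\qquad u=w_t\ge0,\qquad u>0\ \text{ in }\{w>0\}. \tag{1.1}$$
A *solution* is a locally bounded solution of (1.1) in an open subset of $\mathbb R^n\times\mathbb R$. The ice is $\Lambda=\{w=0\}$.

We use the following facts from [C1, CF, B], collected in [FRS, §3]. The functions $D^2w$ and $u$ are locally bounded, and $u$ is continuous and vanishes on $\Lambda$. At each free boundary point the parabolic rescalings of $w$ converge to one of two limits. The limit is either $\frac12(e\cdot x)_+^2$ (a *regular* point) or a homogeneous quadratic polynomial $p(x)\ge0$ with $\Delta p=1$ (a *singular* point).

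### 1.2. Necks

**Definition 1.1.** A singular point is a *neck* if $m=\dim\{p=0\}$ satisfies $1\le m\le n-2$.

We place the neck at $(0,0)$, set $k=n-m\ge2$, and choose coordinates $x=(y,z)\in\mathbb R^k\times\mathbb R^m$ with
$$p=\tfrac12\,y\cdot Ay,\qquad A>0,\qquad \operatorname{tr}A=1 .$$
The *axis* is $\{y=0\}$. The *cross-section* $\Lambda(z,t)$ is the set of $y$, in a fixed small ball, for which $w(y,z,t)=0$.

### 1.3. Notation

We write $X=(x,t)$, $\|X\|=\max\{|x|,|t|^{1/2}\}$, $Q_r=\{\|X\|<r,\ t\le0\}$ and $Q_r(X_0)=X_0+Q_r$. The heat operator is $H=\partial_t-\Delta$, and $G$ is the heat kernel, extended by zero to $t\le0$. We set $F_r(x,t)=r^{-2}F(rx,r^2t)$ and $d(\rho,r)=\max\{\rho/r,r/\rho\}$. Mean values are denoted by $\operatorname{avg}$, and $\gamma$ is Euler's constant. Finally,
$$\sigma=\frac1{2k},\qquad \delta=\frac1{10(n+4)},$$
$$\Theta(a)=\begin{cases}1/|\log a|,&k=2,\\ a^{(k-2)/2},&k\ge3,\end{cases}\qquad \Psi(y)=\begin{cases}\log(2/|y|),&k=2,\\ |y|^{2-k},&k\ge3.\end{cases}$$

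### 1.4. Steady states

For a bounded set $E\subset\mathbb R^k$, let $N_\lambda$ be the Newtonian potential of $\lambda E$, so that $-\Delta N_\lambda=\chi_{\lambda E}$. For $k=2$ the kernel is $-\frac1{2\pi}\log|y|$. It is classical ([DF, (5.4)], [EW]) that there is a closed centred ellipsoid $E=E_A$ for which
$$W_\lambda=p+N_\lambda-N_\lambda(0)$$
is nonnegative and vanishes exactly on $\lambda E$. Thus $W_\lambda$ is a steady solution of $HW=-\chi_{\{W>0\}}$, and $W_\lambda\le p$. We fix the size of $E$ by requiring
$$N_\lambda(0)=\frac{|E|\lambda^2}{4\pi}\,(1+\log\lambda^{-2})\quad(k=2),\qquad N_\lambda(0)=\frac{|E|\lambda^2}{2(k-2)|B_1|}\quad(k\ge3), \tag{1.2}$$
where $B_1$ is the unit ball of $\mathbb R^k$. Then $E=B_1$ when $A=I/k$. For $k=2$, (1.2) says that $\operatorname{avg}_E\log|y|^2=-1$, and the semi-axes of $E$ are twice the eigenvalues of $A$, in reverse order. For small $\lambda$,
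$$0\le N_\lambda(y)\le C\lambda^k\Psi(y)\qquad(|y|\le\tfrac12). \tag{1.3}$$
By convention, $\sqrt a\,E=\emptyset$ when $a\le0$.

## 2. Main results

Our first result gives the shape of the cross-section and the rate at which it closes.

**Theorem 2.1 (Universal rate).** *Let $(0,0)$ be a neck of a solution of (1.1), and define*
$$\lambda(t)=\sqrt{|t|}\times\begin{cases}2e^{-(1+\gamma)/2}\exp\Big(-\sqrt{\tfrac12\big|\log|t|\big|}\Big),&k=2,\\[2mm] \left(\dfrac{2^k\,\Gamma(k/2)}{(k-2)^2\,\big|\log|t|\big|}\right)^{1/(k-2)},&k\ge3.\end{cases}$$
*For every $R>0$, as $t\uparrow0$ and uniformly in $|z|\le R\sqrt{|t|}$,*
$$(1-o(1))\,\lambda(t)E\subset\Lambda(z,t)\subset(1+o(1))\,\lambda(t)E .$$

To leading order, then, every neck is a straight cylinder. The next theorem describes how it widens along the axis, up to and including the singular time.

**Theorem 2.2 (Normal form).** *Let $\kappa_2=2$, and $\kappa_k=4$ for $k\ge3$. At every neck there are an orthogonal projection $\Pi$ of $\mathbb R^m$ and functions*
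$$\varepsilon(r)=(1+o(1))\frac{\lambda(-r^2)}r,\qquad \mathsf e(r)=o\Big(\frac{r^2}{\log|\log r|}\Big)\qquad(r\to0)$$
*with the following property. If $t\le0$ and $r=\max\{|z|,\sqrt{|t|}\}>0$ is sufficiently small, then*
$$\varepsilon(r)\sqrt{\mathsf q-\mathsf e(r)}\;E\subset\Lambda(z,t)\subset\varepsilon(r)\sqrt{\mathsf q+\mathsf e(r)}\;E,\qquad \mathsf q=|t|+\frac{|\Pi z|^2}{\kappa_k\log|\log r|}.$$
*If $\Pi=0$, one may take $\mathsf e(r)=r^2|\log r|^{-\delta/3}$.*

The cross-sections at $t=0$ determine $\Pi$ uniquely.

**Theorem 2.3 (Existence).** *For all $k\ge2$ and $m\ge1$, every orthogonal projection of $\mathbb R^m$ arises at a neck of some solution.*

**Remark 2.4.** In $\mathbb R^3$ we have $k=2$ and $m=1$, so there are two cases. If $\Pi=1$, the ice at the instant of breaking is a double cusp, with cross-section asymptotic to
$$\sqrt2\,e^{-(1+\gamma)/2}\;\frac{|z|\,e^{-\sqrt{|\log|z||}}}{\sqrt{\log|\log|z||}}\;E .$$
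If $\Pi=0$, it is thinner than this by a factor of at least a positive power of $|\log|z||$.

### 2.1. A brief history of prior results

Caffarelli [C1] proved that the free boundary is regular away from the singular points. Blanchet [B] and Lindgren & Monneau [LM] established the uniqueness of $p$ and the basic structure of the singular set. Figalli, Ros-Oton & Serra [FRS] obtained its optimal dimension. For $m\le n-2$ they also showed that the normalized difference $w-p$ converges, along subsequences, to quadratic caloric polynomials. This does not determine the size of $w-p$ or of the ice.

Exact melting rates were first obtained for balls. Herrero & Velázquez [HV] constructed radial solutions. Hadžić & Raphaël [HR] and Zhang [Z] proved radial stability in dimensions two and three. Kriventsov & Weiss [KW] recently showed that all radial solutions, with one or two phases, melt at the rate of [HV]. Their constant for $k\ge3$ agrees with ours.

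Without symmetry, Andreucci, Herrero & Velázquez [AHV] derived a catalogue of singular behaviours by formal matched asymptotics, with ellipses and ellipsoids as limit shapes. The closest rigorous work is that of Fioravanti, Ros-Oton & Torres-Latorre [FRT]. They prove upper and lower bounds, which do not match, near isolated singular points. They also show that the melting time is $C^1$, but not $C^2$, near points with $m\le n-2$. To our knowledge, neither the exact rate nor the axial profile of a neck had been established.

Theorem 2.2 is a counterpart of the classification of blow-up for semilinear heat equations [FK, FL, V] and of the normal form at cylindrical singularities of mean curvature flow [SX]. We borrow from those works the reduction to a matrix Riccati equation for the neutral modes. There the Riccati equation runs in the time $|\log|t||$. Here it runs in the logarithm of that time.

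### 2.2. Methodology and outline of the paper

Our use of a weight is loosely inspired by the weighted method of Hadžić, Navarro & Shkoller [HNS] for the global stability of the two-phase problem. In their setting the coefficient $\partial_Nq$ in the Taylor sign condition decays in time. This produces a critical term, as large as the energy that controls the tangential derivatives of the interface. They introduce weights proportional to $1/\partial_Nq$ on the interface, which leave only a term of favourable sign there. Hopf-type lower bounds keep the weights under control.

A neck presents a similar obstruction. The temperature $u$ and the tangential Hessian $D_z^2w$ both tend to zero, because both are absorbed by the ice, and they do so at the same leading rate. This absorption is much stronger than the effect that shapes the neck. We therefore work with the weight $1/u$, that is, with
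$$-D_z^2w/u .$$
In this quotient the absorption cancels and what remains has a sign. We use the cancellation twice, in supremum norm (Proposition 4.2) and for Gaussian moments (Lemmas 5.1 and 5.2), in place of the higher-order energies of [HNS].

Two further ingredients come from earlier work. Lemma A.1 is a version of a comparison argument of Caffarelli [C2], which [FRS] used to prove $D^2w\ge-Cu$. Heat potentials of the ice are also used in [KW].

Section 3 contains the Hopf-type inequality and the expansion of $w$ away from the axis. Section 4 contains the weighted estimates and identifies the cross-sections. In Section 5 we derive and solve the evolution equations, and in Section 6 we construct examples. We do not treat $k=1$, the two-phase problem, or the finer behaviour along $\ker\Pi$.

## 3. The Hopf-type inequality and the outer expansion

### 3.1. Normalization

Let $v=w-p$, so that $Hv=\chi_\Lambda$ and $v_t=u$. Since $v$ is supercaloric, and caloric where it is positive, $|v|$ is subcaloric. So is $u$. Set
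$$\omega(r)=r^{-2}\sup_{Q_r}|v| ,$$
which tends to $0$ as $r\to0$. We have $p=-v$ on $\Lambda$, and time integrals of $u$ are differences of values of $v$. Hence
$$|y|^2\le Cr^2\omega(r)\ \text{ on }\Lambda\cap Q_r,\qquad u\le C\omega(2r)\ \text{ in }Q_r. \tag{3.1}$$

Let $\eta_0,c_0$ be the constants of Lemma A.1, and let $\omega_*=\omega_*(n,A)$ be sufficiently small. After a parabolic dilation, $w$ is defined near $\overline{Q_2}$ and, for some $M\ge1$,
$$\omega_1:=\sup_{r\le2}\omega(r)\le\omega_*,\qquad u\ge\frac{\omega_1}M\ \text{ in }Q_1\cap\{|y|\ge\eta_0\},\qquad D_z^2w\ge-M\omega_1I\ \text{ in }Q_2. \tag{3.2}$$
In Sections 3 and 4, and in Section 5 through Proposition 5.3, all constants depend only on $n$, $A$ and $M$. Section 6 relies on this uniformity.

### 3.2. The lower bound

**Lemma 3.1 (Hopf-type inequality).** *For $0<r\le2$ we have $\omega(r)\ge c\,\omega_1r^{\sigma/2}$.*

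*Proof.* Let $e_1$ be a unit vector in the $y$-variables, and put $X_r=(re_1/2,-r^2/2)$. Let $g$ be caloric in $B_{3/4}\times(-\frac14,0]$ with zero lateral data. As its initial datum take a fixed bump $0\le g\le1$ supported in $B_{1/8}(e_1/2)$. Then $g\ge c(n)$ in $Q_{1/4}$.

For $r\le1$, the function $\tilde u(x,t)=u(rx,r^2t)$ is positive and caloric in $Q_1\cap\{|y|>\varrho\}$, where $\varrho=C\sqrt{\omega_*}$. Harnack's inequality and the maximum principle give
$$\tilde u\ge c(n)\,u(X_r)\big(g-\Psi(y)/\Psi(\varrho e_1)\big)$$
in the part of the domain of $g$ where $|y|>\varrho$. Since $k\ge2$, we have $\Psi(\varrho e_1)\to\infty$ as $\varrho\to0$. So for each $N\ge4$,
$$u(X_{r/N})\ge c_1(n)\,u(X_r),$$
provided $\omega_*$ is small in terms of $N$. Fix $N$ with $N^{-\sigma/2}\le c_1$ and iterate from $r=1$. By (3.1) and (3.2), the claim holds at the scales $2N^{-j}$. It holds at the other scales because $r^2\omega(r)$ is nondecreasing. ∎

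From now on $\omega=\omega(r)$ and $\theta=\Theta(\omega(r))$. We call $r$ **small** if
$$r\le c_*\Theta(\omega_1)^4\qquad\text{and}\qquad\omega(\rho)\le c_*\ \text{ for all }\rho\le r,$$
where $c_*=c_*(n,A,M)$ is sufficiently small. All $r$ close to $0$ are small. Lemma 3.1 gives $\theta\ge c\,\Theta(\omega_1)r^{1/4}$. Also $\omega_1\ge ce^{-1/\Theta(\omega_1)}$. Hence, for small $r$,
$$r^{1/2}\le\theta,\qquad \omega_1r\le C\omega\theta,\qquad e^{-c/r^2}\le C\omega\theta^3. \tag{3.3}$$

### 3.3. The quadratic part

Fix a cut-off $\zeta$, radial in $x$, equal to $1$ on $Q_{1/2}$ and supported in $Q_{3/4}$. For $r\le\frac12$ put
$$\tau=-2\log r,\qquad V(x,\tau)=(\zeta v)_r(x,-1),\qquad d\mu=(4\pi)^{-n/2}e^{-|x|^2/4}dx,$$
$$S(r)=\int V\Big(\frac{x\otimes x}4-\frac I2\Big)d\mu,\qquad \alpha=\operatorname{tr}S,\qquad P_r=\alpha t+\tfrac12\,x\cdot Sx .$$
The polynomial $P_r$ is caloric, and $S(r)\to0$ as $r\to0$.

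A dot denotes $d/d\tau$. Let $\mathcal L=\Delta-\frac12x\cdot\nabla$ and $K=\{|x|<1/(2r):w_r(x,-1)=0\}$. Let $\phi$ be a polynomial or, if $k=2$, a polynomial plus a polynomial multiple of $\log|y|$. For almost every $\tau$,
$$\frac d{d\tau}\int V\phi\,d\mu=\int V(\mathcal L+1)\phi\,d\mu+\int_K\phi\,d\mu+O(e^{-c/r^2}), \tag{3.4}$$
where $\mathcal L\phi$ is taken in the sense of distributions. The error comes from the cut-off.

**Lemma 3.2.** *For $r/2\le r'\le r\le\frac12$,*
$$\operatorname{avg}_{Q_1}|v_r-P_r|+|S(r)-S(r')|\le C(n,A)\,\mathcal M(r),$$
*where*
$$\mathcal M(r)=\omega_1r+\sum_{j\ge0}\frac{\omega(2^{-j})\,\Theta(\omega(2^{-j}))}{d(2^{-j},r)}.$$

*Proof.* Let $f=H(\zeta v)$, so that $\zeta v=G*f$ and $f=\chi_\Lambda$ in $Q_{1/2}$. Since $vHv\le0$, Caccioppoli's inequality and (3.1) give $\|f\|_{L^1}\le C\omega_1$. Write $Y=(x',t')$. By the semigroup property,
$$S(r)=\int_{t'<-r^2}D^2G(-Y)f(Y)\,dY .$$
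Both $v$ and $\nabla v$ vanish at the origin. So for $X\in Q_r$ we have $v(X)-P_r(X)=\int\mathcal K(X,Y)f(Y)\,dY$, where
$$\mathcal K=G(X-Y)-G(-Y)-x\cdot\nabla G(-Y)-\chi_{\{t'<-r^2\}}\Big(t\,G_t(-Y)+\tfrac12x\cdot D^2G(-Y)x\Big).$$

A derivative of $G$ of parabolic order $j$ is bounded by $C\|Y\|^{-n-j}$. Moreover, $|D^2G(-Y)|\le C|t'|\,\|Y\|^{-n-4}$. If $\|Y\|\ge2r$, Taylor's formula therefore gives $|\mathcal K|\le Cr^3\|Y\|^{-n-3}$. If $\|Y\|\le2r$, estimating each term separately gives $\operatorname{avg}_{X\in Q_r}|\mathcal K|\le Cr\|Y\|^{-n-1}$.

Hence $r^{-2}\operatorname{avg}_{Q_r}|\mathcal K|$ is at most $C\|Y\|^{-n-2}/d(\|Y\|,r)$. The same bound holds for $|D^2G(-Y)|$ on $\{-r^2<t'<-r'^2\}$. Now sum over dyadic shells, using Lemma A.2 inside $Q_{1/2}$ and the $L^1$ bound on $f$ outside. ∎

**Proposition 3.3.** *For small $r$,*
$$|S(r)|\asymp\omega,\qquad \omega(\rho)\le C\omega\,d(\rho,r)^\sigma\quad(0<\rho\le1), \tag{3.5}$$
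$$\int_{Q_R}|v_r-P_r|\le CR^{n+5}\omega\theta\qquad(1\le R\le4\theta^{-\delta}). \tag{3.6}$$

*Proof.* Set $\omega^*(r)=\sup_{\rho\le1}\omega(\rho)d(\rho,r)^{-\sigma}$, so that $\omega^*(\rho)\le\omega^*(r)d(\rho,r)^\sigma$. We have
$$\mathcal M(\rho)\le C\Theta(\omega_*)\omega^*(\rho)+\omega_1\rho .$$
Let $\eta>0$. By Lemma 3.1, $\mathcal M(\rho)\le\eta\,\omega^*(\rho)$ for $\rho\le r_0(\eta,M)$, provided $\omega_*$ is small in terms of $\eta$.

Summing Lemma 3.2 over the dyadic scales between $\rho$ and $r$ gives
$$|S(\rho)-S(r)|\le C\eta\,\omega^*(r)d(\rho,r)^\sigma\qquad(\rho,r\le r_0).$$
Since $|v|$ is subcaloric, $\omega(\rho/2)\le C(|S(\rho)|+\mathcal M(\rho))$. Therefore
$$\omega^*(r)\le C|S(r)|+C\eta\,\omega^*(r)+\omega_1(2r/r_0)^\sigma ,$$
with $C=C(n,A)$. Fix $\eta$ so small that the second term can be absorbed. The third can be absorbed for small $r$, by Lemma 3.1. Conversely, $|S(r)|\le C\omega+C\eta\,\omega^*(r)$ by Lemma 3.2. This proves (3.5).

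By (3.5), $\omega(\rho)\Theta(\omega(\rho))\le C\omega\theta\,d(\rho,r)^{1/2}$. Together with (3.3), this gives $\mathcal M(Rr)\le CR\,\omega\theta$. Apply Lemma 3.2 at the scale $Rr$, and at the dyadic scales between $r$ and $Rr$, to obtain (3.6). ∎

**Corollary 3.4.** *Let $r$ be small, $R=4\theta^{-\delta}$ and $\rho=\theta^{3\delta}$. Then:*

1. *$\{w_r=0\}\cap Q_R\subset\{|y|\le\theta^{6\delta}\}$.*
2. *$|\partial_tv_r-\alpha|+|D^2v_r-S|\le C\omega\theta^{1/2}$ in $Q_1\cap\{|y|\ge\theta^{5\delta}\}$.*
3. *The bound $|v_r-P_r|\le C\omega\theta^{1/2}$ holds pointwise in $Q_{R/2}\cap\{|y|\ge\eta_0\rho\}$, and on average over each $Q_\rho(X_0)\subset Q_R$.*

*Proof.* By (3.1) and (3.5), the ice in $Q_R$ satisfies $|y|\le CR^2\omega^{1/2}$. Also $\omega^{1/2}\le C\theta^{1/k}\le C\theta^{10\delta}$. This gives (1).

Outside this tube $v_r-P_r$ is caloric, so (2) and (3) follow from (3.6) and interior estimates. For (2), use (3.6) on $Q_2$ and $5\delta(n+4)=\frac12$. For (3), use $\rho^{-n-2}R^{n+5}\le C\theta^{-1/2}$. ∎

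## 4. Weighted estimates

### 4.1. The weight $1/u$

**Lemma 4.1.** *For unit vectors $e$ in the $z$-variables, $w_{ee}\ge-Cu$ in $Q_{1/2}\cap\{w>0\}$. For small $r$ we have $\alpha\asymp\omega$.*

*Proof.* Let $F_a=a^{-2}\big(w(x+ae,t)+w(x-ae,t)-2w(x,t)\big)$. This function is supercaloric in $\{w>0\}$ and nonnegative on $\Lambda$, and $F_a\ge-M\omega_1$. By (3.2), Lemma A.1 applies in $Q_1$ to
$$\frac{c_0}{M\omega_1}F_a+\frac{2M}{\omega_1}u .$$
Letting $a\to0$ gives the first claim.

Let $\operatorname{tr}_y$ and $\operatorname{tr}_z$ denote partial traces. Evaluate the first claim at a point with $|y|=r/2$ and use Corollary 3.4(2). This gives
$$-\operatorname{tr}_zS\le C\alpha+C\omega\theta^{1/2}. \tag{4.1}$$
The entries of $\frac14x\otimes x-\frac12I$ are annihilated by $\mathcal L+1$. By (3.4), up to $O(e^{-c/r^2})$,
$$\dot S=\int_K\Big(\frac{x\otimes x}4-\frac I2\Big)d\mu,\qquad \frac{\dot\alpha}n-\operatorname{tr}_y\dot S=\int_K\Big(\frac{k-1}2+\frac{|x|^2}{4n}-\frac{|y|^2}4\Big)d\mu .$$
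On $K$ we have $|y|^2\le C\omega_*(1+|x|^2)$. So the last integral is at least $c|\dot S|-Ce^{-c/r^2}$. Integrate over $(\tau,\infty)$, using $S\to0$:
$$c|S|\le\operatorname{tr}_yS-\frac\alpha n+Ce^{-c/r^2}.$$
Since $\operatorname{tr}_yS=\alpha-\operatorname{tr}_zS$, estimates (4.1), (3.3) and (3.5) give $\omega\le C\alpha$. The reverse inequality is contained in (3.5). ∎

Let $S^z$ be the $z$-block of $S$. Define the symmetric matrix $\mathbf B=\mathbf B(r)$ and the radius $\varepsilon=\varepsilon(r)\ll1$ by
$$\mathbf B=-S^z/\alpha,\qquad N_\varepsilon(0)=\alpha .$$
Then $|\mathbf B|\le C$ and $\varepsilon^k\asymp\alpha\theta$. On the axis,
$$P_r=-\alpha q,\qquad\text{where}\quad q(z,t)=-t+\tfrac12z\cdot\mathbf Bz .$$

### 4.2. Monotonicity of the weighted Hessian

**Proposition 4.2.** *The limit $\mathbf B_\infty=\lim_{r\to0}\mathbf B(r)$ exists, and $\mathbf B(r)\ge\mathbf B_\infty-\theta^{5\delta}I$ for small $r$.*

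*Proof.* Fix a unit vector $e$ in the $z$-variables. Put $b=e\cdot\mathbf B(r)e$ and
$$\beta_e(r)=\sup_{Q_r\cap\{w>0\}}\Big(-\frac{w_{ee}}u\Big).$$
This quantity is nondecreasing in $r$, and it is finite by Lemma 4.1. Corollary 3.4(2) gives $b\le\beta_e(r)+C\theta^{1/2}$.

For the opposite inequality, consider in $Q_1\cap\{w_r>0\}$ the caloric function
$$F=\frac4{\alpha\theta^{5\delta}}\Big(\partial_{ee}w_r+(b+\theta^{5\delta})\,\partial_tw_r\Big).$$
By Lemma 4.1 and (3.1), $F\ge-C\theta^{-5\delta}$, and $\liminf F\ge0$ at the free boundary. By Corollary 3.4(2), $F\ge1$ where $|y|\ge\theta^{5\delta}$. Hence $\operatorname{avg}_{Q_1}F^-\le C\theta^{5\delta(k-1)}\le c_0$. Lemma A.1 gives $F\ge0$ in $Q_{1/2}$. Thus
$$\beta_e(r/2)-\theta^{5\delta}\le b\le\beta_e(r)+C\theta^{1/2}.$$
The monotone function $\beta_e$ is therefore bounded, and $b$ converges to $\inf_r\beta_e(r)$. Since $e$ is arbitrary, both claims follow. ∎

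### 4.3. The cross-sections

**Proposition 4.3.** *Let $r$ be small, $|z|\le\theta^{-\delta}$ and $-1\le t\le0$. With $q=q(z,t)$,*
$$\varepsilon\sqrt{q-\theta^\delta}\;E\subset r^{-1}\Lambda(rz,r^2t)\subset\varepsilon\sqrt{q^++\theta^\delta}\;E .$$

*Proof.* Take $R$ and $\rho$ as in Corollary 3.4, and let $\mathcal Q=Q_\rho((0,z,t))$. By (3.1) and Corollary 3.4(1), the rescaled cross-section lies in $\{|y|<\rho/2\}$. Let $0<a\le CR$. We have three estimates:

- In $\mathcal Q$, $|P_r/\alpha+q|\le CR\rho\le C\theta^{2\delta}$.
- By (1.2), $N_{a\varepsilon}(0)/\alpha=a^2+O(\theta^{1/2})$.
- By (1.3), $N_{a\varepsilon}\le C(R/\rho)^k\varepsilon^k\le C\alpha\theta^{1/2}$, both where $|y|\ge\eta_0\rho$ in $\mathcal Q$ and on average over $\mathcal Q$.

Together with Corollary 3.4(3), they give
$$\frac{w_r-W_{a\varepsilon}}\alpha=a^2-q+\mathcal E\quad\text{in }\mathcal Q ,$$
where $|\mathcal E|\le C\theta^{2\delta}$ for $|y|\ge\eta_0\rho$, and also on average.

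First take $a^2=q^++\theta^\delta$. The function $F=2\theta^{-\delta}(w_r-W_{a\varepsilon})/\alpha$ is supercaloric in $\{W_{a\varepsilon}>0\}$ and nonnegative on $\{W_{a\varepsilon}=0\}$. It is at least $1$ where $|y|\ge\eta_0\rho$, and $\operatorname{avg}F^-\le C\theta^\delta$. Lemma A.1, with $\tilde w=W_{a\varepsilon}$, gives $w_r\ge W_{a\varepsilon}$ in $Q_{\rho/2}((0,z,t))$. This is the second inclusion.

If $q>\theta^\delta$, take $a^2=q-\theta^\delta$ and apply the same argument to $-F$, with $\tilde w=w_r$. This is allowed because $|v_r|\le CR^3\omega\le\eta_0^2\rho^2$ in $\mathcal Q$. We obtain $w_r\le W_{a\varepsilon}$, which is the first inclusion. ∎

## 5. Dynamics of the neck: proofs of Theorems 2.1 and 2.2

In this section $r$ is small and $q=1+\frac12z\cdot\mathbf Bz$. We write $\langle\cdot\rangle$ for the mean with respect to $(4\pi)^{-m/2}e^{-|z|^2/4}dz$, so that $\langle z\otimes z\rangle=2I$. Set
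$$h=\frac{z\otimes z}4-\frac I2,\qquad h_0=\frac{|x|^2}4-\frac n2,\qquad \mathfrak m=(4\pi)^{-k/2}|E|\,\varepsilon^k\asymp\alpha\theta .$$
For convex $F$ of polynomial growth, integration by parts gives
$$\langle hF(q)\rangle=\mathbf B\langle F'(q)\rangle+\langle F''(q)\,\mathbf Bz\otimes\mathbf Bz\rangle,\qquad \langle(\operatorname{tr}h)F(q)\rangle=\langle(q-1)F'(q)\rangle. \tag{5.1}$$
Here $F''(q)$ may be a measure on $\{q=0\}$, where $\nabla q\ne0$.

By (3.5), $|V|\le C\alpha(1+|x|)^3$. On $K$ we also have $|y|^2\le C\alpha(1+|z|)^3$. The Gaussian factor then shows that the region $|z|\ge\theta^{-\delta}$ contributes $O(\alpha\theta^3)$ to every integral in (3.4). By (3.3), the cut-off error is also $O(\alpha\theta^3)$.

### 5.1. The first-order equations

**Lemma 5.1.** *With $F(q)=(q^+)^{k/2}$,*
$$\dot\alpha=-\mathfrak m\big(\langle F'(q)\rangle+O(\theta^\delta)\big),\qquad \dot{\mathbf B}=-\frac{\mathfrak m}\alpha\big(\langle F''(q)\,\mathbf Bz\otimes\mathbf Bz\rangle+O(\theta^\delta)\big). \tag{5.2}$$
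*Moreover, $\mathbf B_\infty=0$ if $k\ge3$, and $\mathbf B_\infty\ge0$ if $k=2$.*

*Proof.* For polynomials $\phi$, Proposition 4.3 gives
$$\int_K\phi\,d\mu=\mathfrak m\big(\langle\phi(0,z)F(q)\rangle+O(\theta^\delta)\big).$$
Use (3.4) with $\phi=h_0$, together with (5.1) and $qF'=\frac k2F$. This gives the equation for $\alpha$. With $\phi=h$ we get $\dot S^z=\mathfrak m(\langle hF(q)\rangle+O(\theta^\delta))$. In
$$\alpha\dot{\mathbf B}=-\dot S^z-\mathbf B\dot\alpha$$
the critical terms $\mathbf B\langle F'(q)\rangle$ cancel, and the equation for $\mathbf B$ follows.

Since $|\dot\alpha|\le C\alpha\theta$ and $\alpha\to0$, we have $\int^\infty\theta\,d\tau=\infty$. By (5.1), the nonnegative matrix $\langle F''(q)\mathbf Bz\otimes\mathbf Bz\rangle$ depends continuously on $\mathbf B$. As $\mathbf B$ converges, this matrix vanishes at $\mathbf B_\infty$.

If $k\ge3$, then $F''>0$ on $(0,\infty)$, so $\mathbf B_\infty=0$. If $k=2$, then $F''$ is the Dirac mass at $0$. The set $\{q=0\}$ must then be empty for $\mathbf B_\infty$, which means $\mathbf B_\infty\ge0$. ∎

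Proposition 4.2 now yields
$$\mathbf B\ge-\theta^{5\delta}I. \tag{5.3}$$
Let $\mathbf B_+$ be the positive part of $\mathbf B$. From now on we redefine
$$q=1+\tfrac12z\cdot\mathbf B_+z\ge1 .$$
This changes $q$ by at most $\theta^{3\delta}$ on $|z|\le\theta^{-\delta}$. So (5.2) remains true with $\mathbf B_+$ on the right-hand sides. Proposition 4.3 also shows that
$$V(0,z)=0\qquad\text{for }|z|\le\theta^{-\delta}. \tag{5.4}$$

### 5.2. The second-order equations for $k=2$

For $k=2$ the main term in the equation for $\mathbf B$ now vanishes, and we need the next order. Put
$$L=\log\varepsilon^{-2}\asymp\theta^{-1},\qquad \ell=L+\log4-\gamma .$$
By (1.2), $\alpha=\mathfrak m(1+L)$. Hence
$$-\frac{\dot\alpha}\alpha=\frac L{1+L}\,\dot L. \tag{5.5}$$

**Lemma 5.2.** *Let $k=2$. There are a scalar $J_0$ and a symmetric matrix $J$, both locally Lipschitz in $\tau$ and of size $O(\alpha\theta^\delta)$, such that*
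$$\ell\dot\alpha=-\alpha-\dot J_0-\mathfrak m\langle\log q\rangle+O(\mathfrak m\theta^\delta), \tag{5.6}$$
$$\ell\alpha\dot{\mathbf B}=\dot J+\mathbf B\dot J_0-\mathfrak m\big\langle q^{-1}\mathbf B_+z\otimes\mathbf B_+z\big\rangle+O(\mathfrak m\theta^\delta). \tag{5.7}$$

*Proof.* Let $\xi=|y|^2/4$, and define
$$\phi=h\,(\log\xi+\gamma),\qquad \phi_0=h_0(\log\xi+\gamma)-\xi-1,$$
$$J=\int V\phi\,d\mu,\qquad J_0=\int V\phi_0\,d\mu .$$
On functions of $\xi$ we have $\mathcal L=\xi\partial_\xi^2+(1-\xi)\partial_\xi$. Also $h_0=\operatorname{tr}h+\xi-1$. Away from the axis, direct computation gives
$$(\mathcal L+1)\phi=-h,\qquad(\mathcal L+1)\phi_0=-h_0 .$$
The distributional parts are polynomials in $z$ times the Dirac mass at $y=0$. By (5.4), they contribute $O(\alpha\theta^3)$ to (3.4).

*Size of $J$ and $J_0$.* We have
$$\int_0^\infty(\log\xi+\gamma)e^{-\xi}d\xi=0,\qquad \int_0^\infty(\xi-1)^2(\log\xi+\gamma)e^{-\xi}d\xi=1=\int_0^\infty(\xi^2-1)e^{-\xi}d\xi .$$
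Together with symmetry, these identities make $\phi$ and $\phi_0$ orthogonal in $L^2(\mu)$ to all Hermite polynomials of degree two. In particular they are orthogonal to $P_r(\cdot,-1)$. So we may replace $V$ by $V-P_r(\cdot,-1)$ in $J$ and $J_0$.

Use Corollary 3.4(3) where $|y|\ge\theta^{3\delta}$ and $|x|<2\theta^{-\delta}$, and the polynomial bound on $V$ elsewhere. This gives $|J|+|J_0|\le C\alpha\theta^\delta$.

*The equations.* Write
$$\log\xi+\gamma=\log(|y|^2/\varepsilon^2)-\ell .$$
The constant $-\ell$ multiplies $\int_Kh\,d\mu$ and $\int_Kh_0\,d\mu$. These equal $\dot S^z$ and $\dot\alpha$ up to $O(\alpha\theta^3)$.

Let $F(q)=q\log q-q$. Since $\operatorname{avg}_E\log|y|^2=-1$, Proposition 4.3 shows that the integral of $\log(|y|^2/\varepsilon^2)$ over the section of $K$ at $z$ is
$$|E|\varepsilon^2\big(F(q)+O(\theta^\delta(1+|z|))\big).$$
Thus (3.4) becomes
$$\dot J=-S^z-\ell\dot S^z+\mathfrak m\langle hF(q)\rangle+O(\mathfrak m\theta^\delta),$$
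$$\dot J_0=-\alpha-\ell\dot\alpha+\mathfrak m\langle(\operatorname{tr}h-1)F(q)-q\rangle+O(\mathfrak m\theta^\delta).$$
Here $F'=\log q$ and $F''=1/q$. By (5.1), the last mean equals $-\langle\log q\rangle$, which proves (5.6).

Now insert both equations into $\alpha\dot{\mathbf B}=-\dot S^z-\mathbf B\dot\alpha$. The terms $S^z$ and $\alpha\mathbf B$ cancel. By (5.1), the terms containing $\langle\log q\rangle$ cancel up to $O(\mathfrak m\theta^\delta)$. This leaves (5.7). ∎

### 5.3. The Riccati equation

Define the slow time $s$ and a corrected matrix $\widetilde{\mathbf B}$ by
$$s=(k-2)\log\frac1\varepsilon,\qquad \widetilde{\mathbf B}=\mathbf B\qquad(k\ge3),$$
$$s=\log L,\qquad \widetilde{\mathbf B}=\mathbf B-\frac{J+\mathbf BJ_0}{\ell\alpha}\qquad(k=2).$$
Then $e^{-s}\asymp\theta$ and $|\widetilde{\mathbf B}-\mathbf B|\le Ce^{-\delta s}$.

**Proposition 5.3.** *For small $r$, the function $s$ is strictly increasing in $\tau$, and*
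$$\frac{d\widetilde{\mathbf B}}{ds}=-2\widetilde{\mathbf B}^2+O\big(|\widetilde{\mathbf B}|^3+e^{-\delta s}\big),\qquad \widetilde{\mathbf B}\ge-Ce^{-\delta s}I. \tag{5.8}$$
*Moreover, $\mathbf B_\infty=0$ for every $k\ge2$.*

*Proof.* If $k\ge3$, then $\alpha$ is proportional to $\varepsilon^2$. So (5.2) gives
$$\dot s=\frac{k(k-2)}4\,\frac{\mathfrak m}\alpha\big(\langle q^{k/2-1}\rangle+O(\theta^\delta)\big)>0,$$
$$\frac{d\mathbf B}{ds}=-\frac{\langle q^{k/2-2}\mathbf B_+z\otimes\mathbf B_+z\rangle}{\langle q^{k/2-1}\rangle}+O(\theta^\delta).$$

If $k=2$, then (5.2) and (5.5) give
$$\dot s=\frac{\mathfrak m}{\ell\alpha}\big(1+O(\theta^\delta)\big)\asymp\theta^2,\qquad |\dot{\mathbf B}|+|\dot\alpha/\alpha|+|\dot\ell|\le C\theta .$$
Differentiate $\widetilde{\mathbf B}$ and use (5.7). The terms in which $J$ and $J_0$ are not differentiated are $O(\theta^{2+\delta})$. Hence
$$\frac{d\widetilde{\mathbf B}}{ds}=-\big\langle q^{-1}\mathbf B_+z\otimes\mathbf B_+z\big\rangle+O(\theta^\delta).$$
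Since $s\to\infty$ and $\widetilde{\mathbf B}\to\mathbf B_\infty\ge0$, this forces $\mathbf B_\infty=0$.

In both cases, (5.8) follows by expanding in $\mathbf B_+$ and using $\langle z\otimes z\rangle=2I$ and (5.3). ∎

### 5.4. Proof of Theorem 2.1

By Proposition 4.3 and $\mathbf B\to0$, it suffices to show that $\varepsilon(r)\sim\lambda(-r^2)/r$. This statement is unaffected by the dilation made in Section 3.1.

Let $k\ge3$. Then $\dot\alpha=-\frac k2\mathfrak m(1+o(1))$. By (1.2) and $k|B_1|=2\pi^{k/2}/\Gamma(k/2)$,
$$\frac d{d\tau}\varepsilon^{2-k}=\frac{(k-2)^2}{2^k\,\Gamma(k/2)}+o(1).$$
Integration gives the claim.

Let $k=2$. Divide (5.6) by $-\alpha$ and use (5.5). We have $\langle\log q\rangle\to0$, and
$$\frac{L\ell}{1+L}=\ell-1+O(1/L),\qquad \frac{\dot J_0}\alpha=\frac d{d\tau}\frac{J_0}\alpha+O(\theta^{1+\delta}).$$
Therefore
$$\frac d{d\tau}\Big(\frac{L^2}2+(\log4-\gamma-1)L-\frac{J_0}\alpha\Big)=1+o(1/L).$$
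This first gives $L\sim\sqrt{2\tau}$. The error then integrates to $o(\sqrt\tau)$, and so
$$L=\sqrt{2\tau}+1+\gamma-\log4+o(1).$$
Since $\varepsilon=e^{-L/2}$, the proof is complete. ∎

### 5.5. Proof of Theorem 2.2

By Proposition 5.3 and Lemma A.3, $2s\mathbf B$ converges to an orthogonal projection $\Pi$. If $\Pi=0$, then $|\mathbf B|\le C\theta^\delta$. Section 5.4 gives
$$4s\sim\kappa_k\log|\log r|,\qquad\theta\le C|\log r|^{-1/2}.$$
Apply Proposition 4.3 at the scale $r=\max\{|z|,\sqrt{|t|}\}$. In the original variables, the quantity under the square roots is
$$|t|+\tfrac12z\cdot\mathbf B(r)z+O(r^2\theta^\delta)=\mathsf q+o\big(r^2/\log|\log r|\big).$$
When $\Pi=0$, the error is $O(r^2\theta^\delta)$. ∎

## 6. Existence of necks: proof of Theorem 2.3

We construct a neck with $\Pi=I$. The general case follows by adding variables on which the solution does not depend, and rotating. For $\Pi=0$, one starts from Step 1 with no $z$-variables.

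**Step 1: A family of dumbbells.** Let $p=|y|^2/(2k)$, and consider the caloric polynomial
$$P=t+\frac{1+m}{2k}|y|^2-\frac12|z|^2 .$$
For $0<\eta\ll1$, let $w\ge0$ be the solution of quadratic growth of $Hw=-\chi_{\{w>0\}}$ in $\mathbb R^n\times(-9,1)$, with datum $(p+\eta P)^+$ at $t=-9$. Existence and the comparison principle in this class are standard.

Comparison gives $w\ge(p+\eta P)^+$, and hence $u=w_t\ge0$. By uniqueness and comparison with reflections, $w$ is radial and nondecreasing in $|y|$, and radial and nonincreasing in $|z|$. For $a\in\mathbb R^m$, the function
$$\tfrac12\big(w(y,z+a,t)+w(y,z-a,t)\big)+\tfrac\eta2|a|^2$$
is a nonnegative supersolution that lies above $w$ initially. So $D_z^2w\ge-\eta I$.

Let $v=w-p$. Since $|v|$ is subcaloric, $|v|\le C\eta(1+|x|^2)$. The ice therefore lies in $\{|y|\le C\sqrt\eta\,(1+|z|)\}$. As $\eta\to0$, every limit of $v/\eta$ is locally bounded, and caloric off the axis. The axis is removable because $k\ge2$. Hence $v/\eta\to P$, smoothly off the axis for $t>-9$.

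At each time the water is connected, by monotonicity in $|y|$. So $u>0$ in $\{w>0\}$ by the strong maximum principle, and $w$ solves (1.1).

Let $t_\eta$ be the last time at which $w(0,t)=0$. Then $t_\eta\le0$. For fixed $a\in(0,1)$, apply Lemma A.1 to a multiple of $-v/\eta$ in a small cylinder with top $(0,-a)$. It shows that $w(0,-a)=0$ when $\eta$ is small. So $t_\eta\to0$, and we translate $t_\eta$ to $0$.

By symmetry, the origin is a singular point. Its polynomial is radial in $y$, nonnegative, and nonincreasing in $|z|$. It therefore equals $p$.

**Step 2: The normalization (3.2) holds uniformly.** We have $u\le C\eta$ in $Q_2$, and $u\ge\eta/2$ in $Q_1\cap\{|y|\ge\eta_0\}$. The points $(y,0,0)$ with $y\ne0$ lie in the water. At these points
$$0\le\Delta_yv=u-\Delta_zw\le C\eta ,$$
because $z=0$ is a maximum in $z$. As $v$ is radial in $y$, we get $0\le v(y,0,0)\le C\eta|y|^2$. Also
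$$0\le v(y,0,0)-v(y,z,t)\le C\eta(|z|^2+|t|)\quad\text{in }Q_2 .$$
Thus $\omega_1\asymp\eta$, and (3.2) holds with $M$ independent of $\eta$.

**Step 3: The neck is nondegenerate.** For fixed $r$, the matrix $S(r)/\eta$ tends to $D^2P+O(e^{-c/r^2})$ as $\eta\to0$. Put $r_\eta=c_*\Theta(\omega_1)^4$. By Lemma 3.2,
$$|S(r)-S(r_\eta)|\le C\eta\big(r+\Theta(\omega_1)|\log r_\eta|\big).$$
Let $\eta\to0$ and then $r\to0$. We find $S(r_\eta)/\eta\to D^2P$. Hence $\mathbf B(r_\eta)\to I$, and the corresponding slow time $s_\eta$ tends to $\infty$.

Every $r\le r_\eta$ is small, so (5.8) holds for $s\ge s_\eta$ with constants independent of $\eta$. By symmetry, $\widetilde{\mathbf B}=\beta I$. For small $\eta$,
$$\beta(s_\eta)\ge\tfrac12,\qquad\frac{d\beta}{ds}\ge-C_1\beta^2-C_1e^{-\delta s}.$$
When $s_\eta$ is large, $(2+2C_1(s-s_\eta))^{-1}$ is a subsolution of this inequality on $[s_\eta,\infty)$. So $\liminf s\beta>0$, and $\Pi=I$. ∎

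## Appendix A. Basic inequalities

**Lemma A.1 (Comparison across a thin tube).** *There are $\eta_0,c_0\in(0,\frac12)$, depending only on $n$, with the following property. Let $X_0$ lie on the axis and let $\mathcal Q=Q_\rho(X_0)$. Let $\tilde w$ satisfy*
$$H\tilde w=-\chi_{\{\tilde w>0\}},\qquad0\le\tilde w\le|y|^2+\eta_0^2\rho^2\qquad\text{in }\mathcal Q .$$
*Let $F$ be bounded, continuous and supercaloric in $\mathcal Q\cap\{\tilde w>0\}$, with $\liminf F\ge0$ at the free boundary. Extend $F^-$ by zero. If $F\ge1$ where $|y|\ge\eta_0\rho$, and $\operatorname{avg}_{\mathcal Q}F^-\le c_0$, then $F\ge0$ in $Q_{\rho/2}(X_0)\cap\{\tilde w>0\}$.*

*Proof.* Rescale so that $\mathcal Q=Q_1$. Since $F^-$ is subcaloric, $F^-\le Cc_0$ in $Q_{3/4}$. Take $X_1\in Q_{1/2}$ with $\tilde w(X_1)>0$. The function
$$\Xi=F-\frac12\Big(\tilde w-\frac{|x-x_1|^2+t_1-t}{2n+1}\Big)$$
is supercaloric in $Q_{1/4}(X_1)\cap\{\tilde w>0\}$, and $\liminf\Xi\ge0$ at the free boundary.

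Consider the parabolic boundary of $Q_{1/4}(X_1)$. Where $|y|\ge\eta_0$, we have $\Xi\ge1-\frac12(1+\eta_0^2)\ge0$. Elsewhere
$$\Xi\ge-Cc_0-\eta_0^2+\frac1{32(2n+1)}\ge0 ,$$
if $c_0$ and $\eta_0$ are small. By the maximum principle, $F(X_1)\ge\frac12\tilde w(X_1)>0$. ∎

**Lemma A.2 (Volume of the ice).** *Under (3.2), for $r\le1$,*
$$|\Lambda\cap Q_r|\le C(n,A)\,r^{n+2}\,\omega(2r)\,\Theta(\omega(2r)).$$

*Proof.* For $k\ge3$ this follows from (3.1). Let $k=2$, rescale to $r=1$, and put $\varrho=C\sqrt{\omega(2)}$. The ice in $Q_2$ lies in $\{|y|\le\varrho\}$.

Test $Hv=\chi_\Lambda$ with the product of
$$\min\{1,\ \log(4/|y|)/\log(4/\varrho)\}$$
and a smooth cut-off that equals $1$ on $Q_1$ and is supported in $Q_2$. The first factor, its gradient and its Laplacian have total mass at most $C/|\log\varrho|$ on $\{|y|\le2\}$. Since $|v|\le4\omega(2)$, the estimate follows. ∎

**Lemma A.3 (The Riccati equation).** *Let $\mathbf B(s)$ be a locally Lipschitz family of symmetric matrices that satisfies (5.8) and tends to $0$. Then $2s\mathbf B$ converges to an orthogonal projection $\Pi$. If $\Pi=0$, then $|\mathbf B|\le Ce^{-\delta s}$.*

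*Proof.* The ordered eigenvalues are locally Lipschitz. At almost every $s$, the derivative of each one equals $e\cdot\mathbf B'e$ for a corresponding unit eigenvector $e$.

The largest eigenvalue $\beta$ satisfies $|\mathbf B|\le|\beta|+Ce^{-\delta s}$. Hence $\beta'\le-\beta^2+Ce^{-\delta s}$ for large $s$. Comparison with a large multiple of $1/s$ gives $|\mathbf B|\le C/s$.

So $\mathbf M=2s\mathbf B$ is bounded, and in the variable $\varsigma=\log s$,
$$\frac{d\mathbf M}{d\varsigma}=\mathbf M-\mathbf M^2+O(e^{-\varsigma}).$$
Each eigenvalue $\nu$ of $\mathbf M$ is a bounded solution of $\nu'=\nu-\nu^2+O(e^{-\varsigma})$. It therefore tends to $0$ or to $1$. The equilibrium $0$ is repelling, so $\nu\to0$ forces $|\nu|\le Ce^{-\varsigma}$. The equilibrium $1$ is attracting, so $\nu\to1$ gives $|\nu-1|\le Ce^{-\varsigma/2}$. Thus $d\mathbf M/d\varsigma$ is integrable, and $\mathbf M$ converges to a projection.

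If $\Pi=0$, then $|\mathbf B|\le Cs^{-2}$. Let $b(s)=\sup_{s'\ge s}|\mathbf B(s')|$. Integrating (5.8) from $s$ to $\infty$ gives $b(s)\le Cs^{-1}b(s)+Ce^{-\delta s}$, and the last claim follows. ∎
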